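\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\V}{{\mathcal{V}}}
\newcommand{\W}{{\mathcal{W}}}

\DeclareMathOperator{\fix}{Fix}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Three-manifolds and the growth rate inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the inequality
$$\limsup \frac1n\log \#\fix(f^n)\geq \limsup\frac1n\log|L(f^n)|$$
proposed by Shub and Sullivan holds for every homeomorphism of a compact $3$-manifold. It also holds for every map of nonzero degree of a closed oriented $3$-manifold with an aspherical summand. No differentiability is required. For homeomorphisms the inequality fails in each dimension greater than three.
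\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a continuous self-map of a compact connected manifold, and let $L(f^n)$ be the Lefschetz number of its $n$-th iterate. Shub and Sullivan \cite{ss}, \cite{shub} asked whether, for smooth $f$,
$$\limsup \frac1n\log^+ \#\fix(f^n)\geq \limsup\frac1n\log^+|L(f^n)|.$$
Following \cite{iprx}, a map satisfying this inequality will be said to {\it have the rate}. The difficulty is that a few periodic points with enormous indices could account for the whole Lefschetz number.

Most of the work on this question concerns surfaces. The map $z\mapsto 2z^2/|z|$ of the sphere does not have the rate. Sufficient conditions were found for branched coverings in \cite{iprx} and for maps preserving a foliation in \cite{hms}; see the survey \cite{xavier}. Myszkowski \cite{mysz} has recently proved that all $C^1$ maps of $S^2$ have the rate. On surfaces of negative Euler characteristic the inequality follows from Jiang's bound for the indices of fixed point classes \cite{jiang2}.

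In dimension three, such bounds were obtained by Jiang and Wang \cite{jw} for orientation preserving homeomorphisms of aspherical manifolds, and by Zhang \cite{zhang1}, \cite{zhang2} for homeomorphisms of Seifert and hyperbolic manifolds. These results leave out connected sums. That case is an essential one: on a connected sum of $k$ copies of $S^2\times S^1$ every matrix in $GL_k(\Z)$ is induced on $H_1$ by a diffeomorphism, and the Lefschetz numbers typically grow exponentially. We settle the question for all invertible maps in dimension three:\\

\noindent
{\bf Theorem A.}
{\em Every homeomorphism of a compact $3$-manifold has the rate.}\\

This is the counterpart for periodic points of Manning's theorem \cite{manning}, by which the entropy conjecture holds for homeomorphisms in dimension at most three. It is not a consequence of that theorem, since positive entropy does not produce periodic points in dimension three.

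Theorem A will be deduced from an estimate that is valid for every iterate and does not require invertibility. Here $N(f^n)$ denotes the Nielsen number.\\

\noindent
{\bf Theorem B.}
{\em Let $f$ be a continuous self-map of a closed oriented $3$-manifold $M$. Assume that $|\deg f|=1$, or that $\deg f\neq0$ and some prime summand of $M$ is aspherical. Then there is a constant $C$ such that
$$\#\fix(f^n)\geq N(f^n)\geq \frac1C\,|L(f^n)|\qquad\text{for all } n\geq1.$$}

In particular, the branched self-coverings of $M$ have the rate as soon as $M$ has an aspherical summand. Some hypothesis on $M$ is needed: the map $(z,s)\mapsto(2z^2/|z|,2s)$ of $S^3=(\mathbb C\times\R)\cup\{\infty\}$ has degree two and two periodic points. Our methods say nothing about smooth maps of $S^3$ of degree $|d|>1$, and we leave that case open.

The dimension in Theorem A cannot be raised:\\

\noindent
{\bf Theorem C.}
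{\em In every dimension $m\geq4$ there is a homeomorphism of a closed manifold with finitely many periodic points and exponentially growing Lefschetz numbers.}\\

The idea of coning off a hyperbolic map and adding a drift comes from Pugh's counterexample to the entropy conjecture for homeomorphisms \cite{pugh}, which lives in higher dimension.

The main ingredient in the proof of Theorem B is Proposition \ref{formula}. It expresses the index of a fixed point class of $f^n$ in terms of the automorphism $\phi$ induced on the fundamental group {\it and of its inverse}. The inverse appears because the essential spheres of $M$ are Poincar\'e dual to the ends of the group. Each term of the formula is then bounded by means of train track maps.

The same formula detects periodic points that homology does not see. Recall that an irreducible automorphism of a free group has an expansion factor \cite{bh}, which may differ from that of its inverse \cite{hm}.\\

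\noindent
{\bf Theorem D.}
{\em Let $f$ be a homeomorphism of the connected sum of $k\geq2$ copies of $S^2\times S^1$ inducing an irreducible automorphism $\phi$ of the free group. If the expansion factors $\lambda$ of $\phi$ and $\mu$ of $\phi^{-1}$ are different, then
$$\limsup\frac1n\log^+\#\fix(f^n)\geq\log\max\{\lambda,\mu\}.$$}

For the prime and JSJ decompositions, geometrization, and the residual finiteness of $3$-manifold groups we refer to \cite{afw} and \cite{hempel}.

\section{A formula for the index.}

\subsection{Fixed point classes.}

We recall some Nielsen theory (see \cite{jiang1}). Let $f$ be a self-map of a finite connected complex $X$. Let $\hat X\to X$ be a regular covering, with deck group $\pi$, to which $f$ lifts. If $\gamma$ is a lift of $f^n$, the projection of $\fix(\gamma)$ depends only on the conjugacy class of $\gamma$ under $\pi$. These projections partition $\fix(f^n)$ into open and closed subsets. We write $I(\gamma)$ for the index of $f^n$ on the subset defined by $\gamma$, so $L(f^n)$ is the sum of the $I(\gamma)$ over the conjugacy classes. Each subset is a union of Nielsen classes. Consequently
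\begin{equation}\label{basic}
|I(\gamma)|\leq C \text{ for all lifts $\gamma$ of $f^n$}\quad\Longrightarrow\quad N(f^n)\geq |L(f^n)|/C.
\end{equation}

Suppose that $X$ is aspherical and $\hat X$ is its universal covering. Then $I(\gamma)$ depends only on the endomorphism $\Phi$ of $\pi$ defined by $\gamma h=\Phi(h)\gamma$, and it will be denoted $i(\pi,\Phi)$. When the fixed points are isolated, it is the sum of the local indices over the orbits of the group $\fix\Phi$ in $\fix(\gamma)$. So, if $\pi'$ is a $\Phi$-invariant subgroup of finite index,
\begin{equation}\label{cover}
i(\pi',\Phi)=[\fix\Phi:\fix\Phi\cap\pi']\cdot i(\pi,\Phi),\qquad\text{hence}\qquad |i(\pi,\Phi)|\leq|i(\pi',\Phi)|.
\end{equation}

\subsection{Traces.}

Let $\phi$ be an automorphism of a group $\pi$. Put
$$\Gamma=\pi\rtimes_\phi\langle t\rangle,\qquad \Gamma_n=\pi t^n,\qquad\Lambda=\Q\pi.$$
For $\gamma\in\Gamma$, let $Z(\gamma)$ be its centralizer in $\pi$. Conjugacy will always mean conjugacy under $\pi$. If $f$ induces $\phi$ on the deck group, the lifts of $f^n$ are identified with the elements of $\Gamma_n$.

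An {\it action of $\Gamma_n$} on a $\Lambda$-module $P$ is a $\phi^n$-semilinear endomorphism of $P$. We regard it as the action of $t^n$, and let $ht^n$ act by composing it with $h$. Suppose that $P$ is free with basis $e_1,\ldots,e_m$. The translates of the $e_j$ form a $\Q$-basis $\mathcal B$, and $\langle p,e\rangle$ will denote the coefficient of $e\in\mathcal B$ in $p\in P$. For $\gamma\in\Gamma_n$ define
$$c_P(\gamma)=\sum_{j=1}^m\ \sum_{\gamma'\text{ conjugate to }\gamma}\langle\gamma'e_j,e_j\rangle=\sum_{e\in Z(\gamma)\backslash\mathcal B}\langle\gamma e,e\rangle .$$

This is the twisted Hattori--Stallings trace. We use its standard properties \cite{bass}, \cite{geo}, \cite{huss}. It does not depend on the basis. By alternating sums, it extends to the modules having a finite resolution by finitely generated projective modules, and it is additive on short exact sequences of such modules. Moreover $I(\gamma)=\sum(-1)^qc_{C_q}(\gamma)$, where $C_*$ is the rational cellular chain complex of $\hat X$. By additivity, if the homology modules of $\hat X$ have such resolutions, then
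\begin{equation}\label{hopf}
I(\gamma)=\sum_q(-1)^q\,c_{H_q(\hat X;\Q)}(\gamma).
\end{equation}
In particular, if $\pi$ has a finite classifying space, then $c_\Q(\gamma)=i(\pi,\gamma)$, where $\gamma$ stands for conjugation by $\gamma$.

\begin{lemma}\label{perm}
Let $Y$ be a $\Gamma$-set with finitely many $\pi$-orbits, whose stabilizers $\pi_y$ have finite classifying spaces. Let $Y^\gamma$ be the set of points fixed by $\gamma$. Then
$$c_{\Q[Y]}(\gamma)=\sum_{y\in Z(\gamma)\backslash Y^\gamma}i(\pi_y,\gamma).$$
The terms coming from one orbit $\pi y$ are the indices of distinct fixed point classes of a single self-map of the classifying space of $\pi_y$.
\end{lemma}

\begin{proof}
The orbits that are not preserved by $\gamma\in\Gamma_n$ do not contribute. If $\pi y$ is preserved, choose $\gamma_0\in\Gamma_n$ fixing $y$. Resolve $\Q[\pi y]$ by inducing a free resolution of $\Q$ from $\pi_y$ to $\pi$. This shows that the contribution of the orbit is the sum of $i(\pi_y,\gamma')$ over the $\pi_y$-conjugacy classes of elements $\gamma'\in\pi_y\gamma_0$ that are $\pi$-conjugate to $\gamma$. The rule $hy\mapsto h^{-1}\gamma h$ is a bijection from $Z(\gamma)\backslash(\pi y)^\gamma$ onto this set of classes.
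\end{proof}

\subsection{Connected sums.}\label{sums}

Let $M$ be a closed oriented $3$-manifold, and let $f:M\to M$ have degree $\epsilon=\pm1$. Then $f$ is surjective on $\pi_1(M)$. This group is finitely generated and residually finite, so $f$ induces an automorphism of it.

Let $\pi$ be the quotient of $\pi_1(M)$ by the subgroup generated by its torsion elements. By the prime decomposition,
$$\pi=G_1*\cdots*G_r*F_k,$$
where the $G_j$ are the fundamental groups of the aspherical summands and $F_k$ is free of rank $k$. Let $\hat M$ be the corresponding covering, and let $\phi$ be the automorphism of $\pi$ induced by $f$. Denote by $\V$ the set of all conjugates of the $G_j$. By Kurosh's theorem $\Gamma$ acts on $\V$ by conjugation, and the stabilizer in $\pi$ of a member of $\V$ is that subgroup itself.

\begin{prop}\label{formula}
Assume that $\pi$ is nontrivial. For every lift $\gamma\in\Gamma_n$ of $f^n$,
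$$I(\gamma)=i(\pi,\gamma)+\epsilon^n\left(c_{\Q[\V]}(\gamma^{-1})-i(\pi,\gamma^{-1})\right).$$
\end{prop}

\begin{proof}
We compute the rational homology of $\hat M$. Its fundamental group is generated by torsion elements, so $H_1=0$. As $\pi$ is infinite, $H_3=0$. By Poincar\'e duality and the vanishing of $H_1$,
$$H_2(\hat M;\Q)\cong H^1_c(\hat M;\Q)\cong H^1(\pi;\Lambda).$$

The lift $\gamma$ is a proper map of degree $\epsilon^n$, so $\gamma_*(\gamma^*\xi\cap[\hat M])=\epsilon^n\,\xi\cap[\hat M]$. Therefore $\gamma_*$ corresponds to $\epsilon^n(\gamma^*)^{-1}$, that is, to $\epsilon^n$ times the natural left action of $\gamma$ on $H^1(\pi;\Lambda)$. In view of (\ref{hopf}), it remains to prove that this module has a finite resolution and that
\begin{equation}\label{ends}
c_{H^1(\pi;\Lambda)}(\gamma)=c_{\Q[\V]}(\gamma^{-1})-i(\pi,\gamma^{-1}).
\end{equation}

Let $P$ be a $\Gamma$-module that is free of finite rank over $\Lambda$. Its dual $P^*=\Hom_\Lambda(P,\Lambda)$ is identified with the span of the $\Q$-basis dual to $\mathcal B$, on which $\gamma$ acts by $\xi\mapsto\xi\circ\gamma^{-1}$. Thus $\langle\gamma e^*,e^*\rangle=\langle\gamma^{-1}e,e\rangle$, and
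$$c_{P^*}(\gamma)=c_P(\gamma^{-1}).$$

Suppose first that $r\geq1$, and let $E$ be the kernel of the augmentation $\Q[\V]\to\Q$. The group $\pi$ acts on a tree with vertex set $\V$, freely on the edges and with finite quotient. The module $E$ is isomorphic to the module of $1$-chains of this tree, so it is free of finite rank. The groups $G_j$ have one end, hence $H^0(G_j;\Lambda)=H^1(G_j;\Lambda)=0$. Applying $\mathrm{Ext}_\Lambda(\,\cdot\,,\Lambda)$ to
$$0\to E\to\Q[\V]\to\Q\to0$$
therefore gives an isomorphism of $\Gamma$-modules $E^*\cong H^1(\pi;\Lambda)$. Since $c_E=c_{\Q[\V]}-c_\Q$, we obtain (\ref{ends}).

If $r=0$, then $\V$ is empty and $\pi$ is free. Let $t$ act on $\Lambda$ by $\phi$, and let $J$ be the augmentation ideal, which is free of rank $k$. The exact sequence $0\to J\to\Lambda\to\Q\to0$ dualizes to
$$0\to\Lambda^*\to J^*\to H^1(\pi;\Lambda)\to0.$$
So the left side of (\ref{ends}) equals $c_J(\gamma^{-1})-c_\Lambda(\gamma^{-1})=-i(\pi,\gamma^{-1})$.
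\end{proof}

\section{Bounds for the index.}

\subsection{Aspherical manifolds.}

Much of this subsection is covered by \cite{jw}, \cite{zhang1} and \cite{zhang2}. We give a proof because reversal of orientation must be allowed for every aspherical manifold. It relies on the following theorem of Jiang, Wang and Zhang.

\begin{thm}\label{surf}\cite{jwz}
Let $\psi$ be a self-map of a compact connected surface $\Sigma$ with $\chi(\Sigma)<0$. For a fixed point class $F$, let $\mathrm{chr}(F)$ be the Euler characteristic of the fixed subgroup of the corresponding endomorphism of $\pi_1(\Sigma)$. Then $\ind(F)\leq\mathrm{chr}(F)$, and the negative numbers among the $\ind(F)+\mathrm{chr}(F)$ have sum at least $2\chi(\Sigma)$.
\end{thm}

We have $\mathrm{chr}(F)\leq1$, and $\mathrm{chr}(F)\leq0$ when the fixed subgroup is nontrivial. Hence:
\begin{enumerate}
\item[(S1)] every class satisfies $|\ind(F)|\leq 1+2|\chi(\Sigma)|$;
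\item[(S2)] the sum of $|\ind(F)|$ over the classes with nontrivial fixed subgroup is at most $2|\chi(\Sigma)|$.
\end{enumerate}

\begin{lemma}\label{bundle}
Let $G$ be the fundamental group of an oriented circle bundle over a compact oriented surface $\Sigma$ with $\chi(\Sigma)<0$, and let $z$ be the class of the fiber. Let $\Phi$ be an endomorphism with $\Phi(z)=z^e$, inducing $\Psi$ on $\pi_1(\Sigma)$.

If $e=1$, then $i(G,\Phi)=0$.

If $e\neq1$, define a homomorphism $j$ on the preimage of $\fix\Psi$ by $\Phi(u)=uz^{j(u)}$, and let $s$ be the order of its image modulo $e-1$. Then
$$i(G,\Phi)=\pm s\cdot i(\pi_1(\Sigma),\Psi).$$
Moreover, at most $|e-1|$ fixed point classes lie over each class of the base.
\end{lemma}

\begin{proof}
Represent $\Phi$ by a fiber preserving map, linear on the fibers, over a map $\psi$ with finitely many fixed points. Its lift to $\tilde\Sigma\times\R$ has the form $(x,y)\mapsto(\tilde\psi(x),ey+\beta(x))$.

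If $e=1$, a suitable rotation of the fibers removes all the fixed points. If $e\neq1$, there is exactly one fixed point over each fixed point of $\tilde\psi$, and the local index is multiplied by the sign of $1-e$. Since $j(z)=e-1$, the group $\fix\Phi=\ker j$ projects isomorphically onto a subgroup of index $s$ in $\fix\Psi$. This gives the formula.

Finally, the lifts over $\tilde\psi$ differ by powers of $z$, and conjugation by $z$ changes a lift by $z^{\pm(e-1)}$.
\end{proof}

\begin{lemma}\label{solv}
Let $G$ be the fundamental group of a closed nilmanifold, or of a torus bundle over the circle with hyperbolic monodromy. Then $|i(G,\Phi)|\leq1$ for every injective endomorphism $\Phi$.
\end{lemma}

\begin{proof}
For nilmanifolds see \cite{anosov} and \cite{fh}. Let $G=\Z^2\rtimes_A\Z$ with $A$ hyperbolic. The subgroup $\Z^2$ is the kernel of $G\to H_1(G;\Q)$, so $\Phi$ preserves it. If $\Phi$ acts by $B$ on $\Z^2$ and by $m$ on the quotient, then $BA=A^mB$, which forces $m=\pm1$.

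If $m=1$, then $\Phi$ is represented by a map that covers a nontrivial rotation of the circle, and there are no fixed points. If $m=-1$, it is represented by a map that covers a reflection. The two fixed points of the reflection lie in different classes, with trivial fixed subgroups. So each index is the index of a class of a torus map, which is $0$ or $\pm1$.
\end{proof}

\begin{prop}\label{asph}
Let $G$ be the fundamental group of a closed orientable aspherical $3$-manifold. Then $|i(G,\Phi)|$ is bounded as $\Phi$ ranges over the automorphisms of $G$.
\end{prop}

\begin{proof}
By (\ref{cover}) we may replace $G$ by a characteristic subgroup of finite index. By geometrization and \cite{hempel}, we may then assume that the manifold is of one of the following kinds:
\begin{enumerate}
\item hyperbolic;
\item as in Lemma \ref{solv};
\item an oriented circle bundle over a closed oriented hyperbolic surface;
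\item a manifold with a nontrivial JSJ decomposition, whose pieces are hyperbolic or are products $\Sigma\times S^1$ with $\Sigma$ orientable and $\chi(\Sigma)<0$.
\end{enumerate}
In the first case $\mathrm{Out}(G)$ is finite. The second case is Lemma \ref{solv}. The third follows from (S1) and Lemma \ref{bundle} with $e=\pm1$.

In the last case, let $T$ be the barycentric subdivision of the Bass--Serre tree of the decomposition, with vertex set $V$ and edge set $E$. The decomposition is canonical, so $G\rtimes_\Phi\langle t\rangle$ acts on $T$ without inversions. The augmented chain complex of $T$ and Lemma \ref{perm} give
\begin{equation}\label{jsj}
i(G,\Phi)=\sum_{v\in Z(t)\backslash V^t}i(G_v,t)-\sum_{e\in Z(t)\backslash E^t}i(G_e,t).
\end{equation}
It is enough to bound the contribution of each $G$-orbit of vertices or edges. Recall that this contribution is a sum of indices of distinct classes of one map.

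Suppose that the stabilizer is a torus group, on which $t$ acts by a matrix $B$. Then $t^2$ preserves an adjacent piece. If that piece is hyperbolic, $B$ has finite order. If it is a product, $B^2$ preserves the direction of the fiber. In both cases the eigenvalues of $B$ have modulus one, and the sum of the absolute values of all the indices is $|\det(\mathrm{Id}-B)|\leq4$.

The group of a hyperbolic piece has finitely many outer automorphisms, so the corresponding sum is bounded as well.

Consider finally a piece $\Sigma\times S^1$. By Lemma \ref{bundle} we may assume that the fiber is reversed. Then at most two classes lie over each class of the base, and their indices are at most twice that of the base class in absolute value. If $t$ fixes only one vertex of $T$, then (\ref{jsj}) has only one term, which is bounded by (S1).

Otherwise every fixed vertex belongs to a fixed edge. For each fixed vertex in our orbit, the automorphism $\Psi$ of $\pi_1(\Sigma)$ induced by $t$ therefore sends the class $b$ of some boundary curve to $b^{\pm1}$. The base classes with $\Psi(b)=b$ have bounded total index by (S2). Two lifts that invert $b$ differ by a power of $b$, and conjugation by $b$ changes such a lift by $b^{\pm2}$. So there are at most two base classes of this second type for each boundary component, and (S1) applies to them.
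\end{proof}

\subsection{Train tracks.}\label{tt}

Let $\pi=G_1*\cdots*G_r*F_k$ be as in subsection \ref{sums}, with $r+k\geq2$, and let $\phi$ be an automorphism.

A {\it free factor system} is the set of conjugates of the groups $H_j$ in some decomposition $\pi=H_1*\cdots*H_p*F_q$, where $p\geq0$ and the $H_j$ are nontrivial. It is {\it proper} if it is not $\{\pi\}$. One system is below another if each of its members is contained in a member of the other, and chains for this order are finite. So there is a maximal proper $\phi$-invariant system $\W$ above $\V$.

We use the following theorem of Francaviglia and Martino, which extends a theorem of Bestvina and Handel \cite{bh}.

\begin{thm}\label{train}\cite[Theorem 8.24]{fm}
There is a simplicial metric $\pi$-tree $T$, with finite quotient and trivial edge stabilizers, whose nontrivial vertex stabilizers are the members of $\W$. There are also a number $\lambda\geq1$ and a map $g:T\to T$ with $g(hx)=\phi(h)g(x)$, sending vertices to vertices, such that on every edge each iterate $g^j$ is injective and multiplies lengths by $\lambda^j$.
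\end{thm}

For $\gamma=ht^n$ with $n\geq1$, put $g_\gamma=hg^n$. A segment is {\it legal} if all the iterates of $g$ are injective on it. A {\it direction} is a germ of segments issuing from a point. The map $g$ acts on directions, and $\pi$ acts freely on them. The vertices with nontrivial stabilizer will be called {\it singular}; all other points have finite valence.

For two points, or two directions, we write $p\approx q$ if $g^j(p)=g^j(q)$ for some $j$. Two remarks will be used:
\begin{enumerate}
\item[(R1)] Distinct singular vertices are not equivalent, because $g$ permutes the singular vertices as $\phi$ permutes $\W$.
\item[(R2)] A direction is equivalent to at most one direction in each $\pi$-orbit, because $g^j(h\delta)=\phi^j(h)g^j(\delta)$ and the action is free.
\end{enumerate}

\begin{defi}
A folding pair consists of two legal segments $\alpha,\beta:[0,\ell]\to T$, parametrized by arc length and meeting only at their common origin, such that $\alpha(s)\approx\beta(s)$ for $0\leq s<\ell$ and $\alpha(\ell)\not\approx\beta(\ell)$.
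\end{defi}

The next lemma is a form of the finiteness of indivisible Nielsen paths (see \cite{bh}, and \cite{dl}, \cite{lyman} for free products). We prove it in the form we need. Note that $T$ is not locally finite in general.

\begin{lemma}\label{pairs}
If $\lambda>1$, there are finitely many folding pairs up to the action of $\pi$.
\end{lemma}

\begin{proof}
We first bound the length. As $\W$ is invariant and $\pi$ acts freely on the edges, there is a continuous map $g':T\to T$ with $g'(hx)=\phi^{-1}(h)g'(x)$. The map $g'g$ commutes with $\pi$, so it moves points a bounded distance. Hence there is a constant $K$ such that $g(p)=g(q)$ implies $d(p,q)\leq K$.

Fix $s<\ell$ and let $d_j$ be the distance between $g^j\alpha(s)$ and $g^j\beta(s)$. The segment joining these points is the union of two legal segments of length $d_j/2$. If their images overlap in a segment of length $a$, then two points at distance $2a/\lambda$ have the same image. Thus
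$$d_{j+1}=\lambda d_j-2a\geq\lambda(d_j-K).$$
Since $d_j$ eventually vanishes, $2s=d_0\leq\lambda K/(\lambda-1)$. So $\ell$ is bounded.

Next we count the edge paths that can carry $\alpha$ and $\beta$. For each $s<\ell$ the outgoing directions of $\alpha$ and $\beta$ at time $s$ are equivalent. In particular the origin is a vertex. Up to the action of $\pi$ there are finitely many choices for the first edge of $\alpha$. By (R2), there are then finitely many choices for the first edge of $\beta$.

Suppose that the segments are known up to a time $s\in(0,\ell)$ at which one of them reaches a vertex. The points $\alpha(s)$ and $\beta(s)$ are distinct and equivalent. By (R1) one of them has finite valence, which leaves finitely many choices for the outgoing direction there. By (R2) there are then finitely many choices at the other point. As $\ell$ is bounded, this happens a bounded number of times.

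Finally, the two edge paths determine $\ell$: it is the first time at which their points are not equivalent.
\end{proof}

\begin{lemma}\label{delta}
If $\lambda>1$, there is a set $\Delta$ of directions, consisting of finitely many $\pi$-orbits, with the following property. Whenever $g_\gamma$ has more than one fixed point, it fixes a direction of $\Delta$ at each of them.
\end{lemma}

\begin{proof}
Let $\Delta$ consist of the directions issuing from the ends $\alpha(\ell)$, $\beta(\ell)$ of folding pairs and pointing to the origin. Lemma \ref{pairs} gives the finiteness.

Let $x$ be a fixed point of $g_\gamma$, $\gamma\in\Gamma_n$, and suppose that there is another one. Each edge contains at most one fixed point. So there is a fixed point $y\neq x$ such that $\sigma=[x,y]$ has no fixed point in its interior. Write $\sigma$ as a concatenation of maximal legal segments $\sigma_1,\ldots,\sigma_m$, starting at $x$. Legal segments are expanded, so $m\geq2$.

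Let $J_j$ be the nearest point projection of $g_\gamma(\sigma_j)$ to $\sigma$. Since $g_\gamma(\sigma_j)$ is legal, $J_j$ is contained in one of the maximal legal segments. The intervals $J_1,\ldots,J_m$ form a path from $x$ to $y$, so they cover $\sigma$. It follows that $J_j=\sigma_j$ for all $j$, with the same orientation. In particular $g_\gamma(\sigma_j)\supset\sigma_j$, and each $\sigma_j$ contains a fixed point. Hence $m=2$.

Let $o$ be the common point of $\sigma_1$ and $\sigma_2$, and put $\alpha=[o,x]$, $\beta=[o,y]$. For every $j\geq1$ we have
$$g_\gamma^j(\alpha)=[g_\gamma^j(o),o]\cup\alpha,\qquad g_\gamma^j(\beta)=[g_\gamma^j(o),o]\cup\beta.$$
Comparing lengths shows that $\alpha$ and $\beta$ have the same length $\ell$. If $s<\ell$ and $\lambda^{nj}(\ell-s)\geq\ell$, then $g_\gamma^j$ sends $\alpha(s)$ and $\beta(s)$ to the same point of $[g_\gamma^j(o),o]$. The ends $x$ and $y$ are distinct fixed points, so they are not equivalent. Thus $\alpha,\beta$ is a folding pair, and $g_\gamma$ fixes the direction at $x$ pointing to $o$.
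\end{proof}

\begin{lemma}\label{orbits}
There is a constant $D$ with the following property. For every $n\geq1$ and $\gamma\in\Gamma_n$, the vertices fixed by $g_\gamma$ form at most $D$ orbits under $Z(\gamma)$, and so do the edges $e$ such that $g_\gamma(e)\supset e$.
\end{lemma}

\begin{proof}
Two elements of $\Gamma_n$ that fix the same direction, or preserve the same edge, are equal. Indeed, they differ by an element of $\pi$ with the same property. If $g_\gamma$ fixes both $\delta$ and $h\delta$, then $\gamma$ and $h^{-1}\gamma h$ fix $\delta$, and so $h\in Z(\gamma)$. Therefore the fixed directions in a given $\pi$-orbit form at most one $Z(\gamma)$-orbit. The same holds for preserved edges.

Suppose that $\lambda=1$. An edge with $g_\gamma(e)\supset e$ is then preserved, which gives the bound for edges. If two vertices are fixed, the segment between them is fixed pointwise. So either there is at most one fixed vertex, or each fixed vertex belongs to a preserved edge.

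Suppose that $\lambda>1$. By Lemma \ref{delta}, the fixed points of $g_\gamma$ form a bounded number of $Z(\gamma)$-orbits. An edge with $g_\gamma(e)\supset e$ contains a fixed point. Either this point is interior to $e$, or it is a vertex and the direction of $e$ at it is fixed. The directions at vertices form finitely many $\pi$-orbits, so the bound follows.
\end{proof}

\subsection{Free products.}

\begin{prop}\label{free}
Let $\pi=G_1*\cdots*G_r*F_k$ be as above, with $r+k\geq1$, and let $\phi$ be an automorphism. There is a constant $C$ such that, for all $\gamma\in\Gamma\setminus\pi$,
$$|i(\pi,\gamma)|\leq C\qquad\text{and}\qquad\#\left(Z(\gamma)\backslash\V^\gamma\right)\leq C.$$
\end{prop}

\begin{proof}
We argue by induction on $r+k$. If $r+k=1$, then $\pi$ is $\Z$ or $G_1$, and the statement is clear or follows from Proposition \ref{asph}.

Let $r+k\geq2$. Replacing $t$ by $t^{-1}$ if necessary, it is enough to consider $\gamma\in\Gamma_n$ with $n\geq1$. Take $\W$, $T$ and $g$ as in subsection \ref{tt}, and identify $\W$ with the set of singular vertices.

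Each $H\in\W$ is a free product of the same type with a smaller value of $r+k$, and the conjugates of its aspherical factors are the members of $\V$ contained in $H$. The group $H$ is its own normalizer in $\pi$, and $\phi$ permutes the finitely many conjugacy classes in $\W$. So the normalizer of $H$ in $\Gamma$ has the form $H\rtimes\langle t_H\rangle$. Let $C'$ be a constant given by the induction hypothesis for all these groups; it exists because they form finitely many conjugacy classes.

By Lemma \ref{orbits}, $\W^\gamma$ consists of at most $D$ orbits under $Z(\gamma)$. Every member of $\V^\gamma$ is contained in a unique $H\in\W$, and this $H$ belongs to $\W^\gamma$. Hence $\V^\gamma$ consists of at most $DC'$ orbits.

The maps $g_\gamma$ act on the exact sequence $0\to C_1(T)\to C_0(T)\to\Q\to0$ and preserve the submodule $\Q[\W]$ of $C_0(T)$. By additivity,
\begin{equation}\label{tree}
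i(\pi,\gamma)=c_{\Q[\W]}(\gamma)+c_{C_0(T)/\Q[\W]}(\gamma)-c_{C_1(T)}(\gamma).
\end{equation}
By Lemma \ref{perm}, the first term is at most $DC'$ in absolute value. The other two modules are free. The second term counts the $Z(\gamma)$-orbits of fixed nonsingular vertices. As $g_\gamma$ is injective on edges, the third counts with signs the $Z(\gamma)$-orbits of edges with $g_\gamma(e)\supset e$. Each of them is at most $D$ in absolute value, by Lemma \ref{orbits}.
\end{proof}

\section{Proof of Theorems A and B.}

\subsection{Maps of degree $\pm1$.}

We use the notation of subsection \ref{sums}. If $\pi$ is trivial, then $M$ is a rational homology sphere and $|L(f^n)|\leq2$. In this case Theorem B holds with $C=2$, since $N(f^n)\geq1$ whenever $L(f^n)\neq0$.

Otherwise, Proposition \ref{free} bounds $i(\pi,\gamma)$ and $i(\pi,\gamma^{-1})$ for all the lifts $\gamma$ of all the iterates of $f$. By Lemma \ref{perm} and Proposition \ref{free}, $c_{\Q[\V]}(\gamma^{-1})$ is a sum of a bounded number of terms. Each term is the index of an automorphism of some $G_j$, which is bounded by Proposition \ref{asph}. So Proposition \ref{formula} shows that $I(\gamma)$ is bounded, and (\ref{basic}) gives Theorem B for these maps.

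\subsection{Maps of higher degree.}

Now let $|\deg f|\geq2$, and assume that $M$ has an aspherical summand. By a theorem of Wang \cite{wang}, together with geometrization, $M$ is finitely covered by a torus bundle over the circle or by the product of a closed hyperbolic surface and a circle. Moreover $f$ is homotopic to a covering map. Thus $M$ is aspherical, and $f$ induces an injective endomorphism $\phi$ of $G=\pi_1(M)$ whose image has finite index.

The lifts of $f^n$ induce the endomorphisms $\Phi(u)=h\phi^n(u)h^{-1}$, with $h\in G$. Every subgroup of finite index of $G$ contains one that is invariant under all endomorphisms. By (\ref{basic}) and (\ref{cover}), it suffices to bound $i(G',\Phi)$ for one such subgroup $G'$. In the case of torus bundles we choose $G'$ so that Lemma \ref{solv} applies.

In the other case we choose $G'$ inside the group of the product. Then $G'$ is as in Lemma \ref{bundle}, and it has a homomorphism to $\Z$ that does not vanish on the generator $z$ of its center. The centralizer of $\phi(G')$ in $G'$ is $\langle z\rangle$, so $\phi(z)=z^e$. The endomorphism induced on the surface group $S=G'/\langle z\rangle$ has an image of finite index, so it is an automorphism. Therefore $|e|=|\deg f|\geq2$.

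Define $\sigma:G\to\{\pm1\}$ by $hzh^{-1}=z^{\sigma(h)}$, and note that $\sigma\phi=\sigma$. Let $U$ be the space of homomorphisms $\omega:G'\to\Q$ such that
$$\omega(huh^{-1})=\sigma(h)\omega(u)\qquad\text{for all }h\in G,\ u\in G'.$$
The map $\omega\mapsto\omega\phi$ preserves $U$ and the subspace $U_0=\{\omega(z)=0\}$. Averaging over $G/G'$ shows that $U\neq U_0$, and the map acts on $U/U_0$ as multiplication by $e$. Its eigenvalues on $U_0\subset H^1(S;\Q)$ are algebraic units, so they are different from $e$. Hence there is an integer valued $\omega\in U$ with $\omega(z)\neq0$ and $\omega\phi=e\omega$.

For $\Phi$ as above we have $\Phi(z)=z^{e'}$ and $\omega\Phi=e'\omega$, where $e'=\sigma(h)e^n\neq1$. If $\Phi(u)=uz^{j(u)}$, it follows that
$$\omega(z)\,j(u)=(e'-1)\,\omega(u).$$
So the number $s$ of Lemma \ref{bundle} is at most $|\omega(z)|$, independently of $h$ and $n$. Together with (S1), this bounds $i(G',\Phi)$ and completes the proof of Theorem B.

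The dependence of this bound on $f$ cannot be avoided: the indices of arbitrary self-maps of the product of a genus two surface and a circle are unbounded \cite{zz}.

\subsection{Proof of Theorem A.}

For closed orientable manifolds, Theorem A is contained in Theorem B.

Let $M$ be closed and nonorientable. Let $\iota$ be the deck involution of the orientation covering and $\bar f$ a lift of $f$, which commutes with $\iota$. Then
$$2L(f^n)=L(\bar f^n)+L(\iota\bar f^n).$$
If $n=2^am$ with $m$ odd, then $\iota\bar f^n=(\iota\bar f^{2^a})^m$. Applying Theorem B to $\bar f$ and to $\iota\bar f^{2^a}$, we find a constant $C_a$ such that $|L(f^n)|\leq C_a\,\#\fix(f^n)$ for all these $n$.

Suppose that the Lefschetz numbers have exponential growth rate $\log\rho>0$. Then $L(f^n)=\rho^nu(n)+o(\rho^n)$, where $u(n)=\sum m_j\theta_j^n$, the $m_j$ are nonzero integers, and the $\theta_j$ are distinct numbers of modulus one. The sequence $u$ is bounded and has positive mean square. So $|u(n)|$ is bounded away from zero on a set of positive lower density. The multiples of $2^b$ have density $2^{-b}$. Hence, for some $a$, that set contains infinitely many integers $2^am$ with $m$ odd, and $f$ has the rate.

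Finally, let $M$ have nonempty boundary, and let $Df$ be the homeomorphism induced on its double. We have
$$2L(f^n)=L((Df)^n)+L(f^n|_{\partial M}),\qquad \#\fix((Df)^n)\leq2\,\#\fix(f^n).$$
We already know that $Df$ has the rate. A homeomorphism $\psi$ of a closed surface satisfies $|L(\psi)|\leq C\,\#\fix(\psi)$, with $C$ depending only on the surface. This follows from (S1) on the components with $\chi<0$, from Lemma \ref{solv} on tori, and from $|L|\leq2$ on the remaining components. So neither term on the right of the first identity grows at a larger exponential rate than $\#\fix(f^n)$. \qed

\section{Proof of Theorem C.}

Consider the open book decomposition of $S^3$ given by the figure-eight knot. Its page is a torus with one hole, and its monodromy $\vartheta$ acts on the homology of the page by $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Let $h$ be the homeomorphism of $S^3$ that acts as $\vartheta$ on every page and fixes the binding.

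Two opposite pages form a surface $\Sigma$, which splits $S^3$ into two handlebodies $V$ and $V'$. All three are invariant under $h$. Putting $a_n=\tr A^n$, we have
$$L(h^n|_V)=L(h^n|_{V'})=1-a_n,\qquad L(h^n|_\Sigma)=2(1-a_n).$$

Let $Q=[-1,1]^2$, and consider the following subset of $S^3\times Q$:
$$(\Sigma\times Q)\ \cup\ \big(V\times\{\pm1\}\times[-1,1]\big)\ \cup\ \big(V'\times[-1,1]\times\{\pm1\}\big).$$
Let $X$ be the space obtained from it by collapsing to a point the fiber over each of the four corners of $Q$.

We claim that $X$ is a closed $4$-manifold. Near the fiber over an interior point of a side, it is the product of an interval and a handlebody with an open collar attached. A neighborhood of a corner is the cone on $V\cup(\Sigma\times[0,1])\cup V'$, and this space is a $3$-sphere. This proves the claim.

Choose an increasing homeomorphism $\tau$ of $[-1,1]$ with $\tau(u)>u$ for $|u|<1$, and define a homeomorphism of $X$ by
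$$f(x,u,v)=(h(x),\tau(u),\tau(v)).$$
Its only periodic points are the four corners. To compute $L(f^n)$, add the compactly supported Lefschetz numbers of the parts lying over the corners, the four open sides and the open square:
$$L(f^n)=4-4(1-a_n)+2(1-a_n)=2+2a_n.$$
This grows exponentially, which settles the case $m=4$.

For $m>4$, take the product of $f$ with the map $y\mapsto-2y$ of $S^{m-4}=\R^{m-4}\cup\{\infty\}$. That map has two periodic points, and its odd iterates have Lefschetz number $2$. \qed

\section{Proof of Theorem D.}

Here $\V$ is empty, and irreducibility means that we can take $\W$ empty too. So $\pi$ acts freely on $T$, and Proposition \ref{formula} reads
$$I(\gamma)=i(\pi,\gamma)-\epsilon^n\,i(\pi,\gamma^{-1}).$$
Let $P$ and $P'$ be the transition matrices of train track maps for $\phi$ and $\phi^{-1}$. They are irreducible, with spectral radii $\lambda$ and $\mu$. The argument is symmetric in the two maps, so we assume that $\lambda>\mu\geq1$.

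For each conjugacy class in $\Gamma_n$, take a representative $\gamma$ and count the $Z(\gamma)$-orbits of edges with $g_\gamma(e)\supset e$. The sum of these numbers over all the classes is $\tr P^n$.

Call a class {\it exceptional} if $g_\gamma$ fixes a vertex or a direction of $\Delta$. Since the action is free, the number of exceptional classes is bounded independently of $n$. By Lemma \ref{orbits}, each of them contributes at most $D$ to the sum. Any other class that contributes has a single fixed point, by Lemma \ref{delta}, and this point is interior to an edge. Such a class contributes exactly one, and $i(\pi,\gamma)=\pm1$ by (\ref{tree}). So at least $\tr P^n-O(1)$ classes have $i(\pi,\gamma)\neq0$.

On the other hand, (\ref{tree}) applied to $\phi^{-1}$ shows that at most $\tr P'^n+O(1)$ classes have $i(\pi,\gamma^{-1})\neq0$. Therefore
$$\#\fix(f^n)\geq N(f^n)\geq\tr P^n-\tr P'^n-O(1).$$
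As $\limsup(\tr P^n)^{1/n}=\lambda$ and $\tr P'^n=O(\mu^n)$, the theorem follows. \qed

\end{document}
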